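\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{Gap lengths and H\"older continuity through the critical coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the length of every spectral gap of the almost Mathieu operator from both sides, uniformly as the coupling $\lambda$ crosses its critical value. If the partial quotients of the frequency are bounded on average, the gap with label $k$ has length $e^{-|k||\ln\lambda|}$ up to a power of $|k|$. In particular, all critical gaps obey a power-law lower bound. A quasi-polynomial version holds for almost every frequency. We also show that the critical integrated density of states is H\"older continuous if and only if the partial quotients are bounded on average. The proofs rest on a bound for transfer matrices which holds at every coupling and every irrational frequency.
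\end{abstract}

\maketitle

\section{Introduction}

We study the almost Mathieu operator on $l^2(\Z)$,
\begin{equation}
(Hu)_n=u_{n+1}+u_{n-1}+2\lambda\cos 2\pi(x+n\alpha)\,u_n,
\end{equation}
with coupling $\lambda>0$, irrational frequency $\alpha\in(0,1)$ and phase $x$. Let $\Sigma$ be its spectrum and $N$ its integrated density of states. For $k\ne0$, the gap $G_k=G_k(\lambda)$ is the interior of the interval on which $N=k\alpha \bmod 1$.

Avila and Jitomirskaya \cite[Theorems 1.1 and 1.2]{AJ2} proved that, for Diophantine $\alpha$ and $\lambda\neq1$, every $G_k$ is non-empty and $N$ is $1/2$-H\"older. Their method, quantitative Aubry duality, needs exponential decay in the dual model. The rate of that decay vanishes at $\lambda=1$, and their constants are not controlled as $\lambda\to1$. Our purpose is to obtain estimates that hold across the transition.

The relevant arithmetic quantity is the sum $S_\nu=a_1+\dots+a_\nu$ of the partial quotients of $\alpha$. For $\kappa\ge1$ let
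\[
\cA_\kappa=\{\alpha:\ S_\nu=O(\nu^\kappa)\}.
\]
All these frequencies are Diophantine. The class $\cA_1$ has measure zero and contains every number of bounded type, such as the golden mean. For $\kappa>1$ the class $\cA_\kappa$ has full measure: apply the ergodic theorem for the Gauss map to $S_\nu^{1/\kappa}\le\sum_{j\le\nu}a_j^{1/\kappa}$.

\subsection{Lengths of the gaps}

The dry Ten Martini Problem asks whether all gaps are open. After \cite{CEY,P,AJ2}, it was solved for $\lambda\ne1$ by Avila, You and Zhou \cite{AYZ}. The case $\lambda=1$ was recently settled by Borgnia and Faust \cite{BF}. Work of Avila, You and Zhou on that case, which we have not seen, is also reported in \cite{GJY}.

The sizes of the gaps are well understood for fixed $\lambda\ne1$ and Diophantine $\alpha$. Exponential upper and lower bounds are due to Leguil, You, Zhao and Zhou \cite{LYZZ}. Ge, You and Zhou \cite{GYZ} found the lower bound with the exact rate, so that $|k|^{-1}\ln|G_k|\to-|\ln\lambda|$. The constants in these works depend on $\lambda\neq1$. At $\lambda=1$ there are lower bounds for a sequence of central gaps at special frequencies \cite{K}, and computer-assisted bounds for finitely many gaps \cite{FP}. We know of no earlier subexponential lower bound covering all labels.

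\begin{thm}\label{gaps}
Let $\alpha\in\cA_\kappa$ and $\Lambda>1$. There is $C=C(\alpha,\kappa,\Lambda)$ such that, for all $k\ne0$ and all $\lambda\in[\Lambda^{-1},\Lambda]$,
\begin{equation}\label{main}
\Big|\,\ln|G_k(\lambda)|+|k|\,|\ln\lambda|\,\Big|\le C\big(\ln(|k|+3)\big)^{\kappa^2}.
\end{equation}
Moreover, $|G_k(1)|\le C(\ln(|k|+3))^\kappa/|k|$.
\end{thm}

Thus for the golden mean, and for every $\alpha\in\cA_1$,
\[
c\,|k|^{-C}\le|G_k(1)|\le C\,\frac{\ln(|k|+3)}{|k|},\qquad k\neq0 .
\]
For almost every $\alpha$, the exponent $\kappa^2$ in \eqref{main} can be any number larger than $1$.

\subsection{The integrated density of states}

H\"older continuity of $N$ at $\lambda=1$ is known to fail for a null set of Diophantine frequencies \cite[remark after Corollary 8.6]{B}, and for well approximated frequencies \cite{ALSZ}. To our knowledge it had not been established for any irrational frequency.

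\begin{thm}\label{holder}
Let $\alpha\in\cA_\kappa$. There are $C,c>0$ such that, for all $\lambda>0$ and $0<|E-E'|<1$,
\[
|N(E)-N(E')|\le C\exp\big(-c\,\big|\ln|E-E'|\big|^{1/\kappa}\big).
\]
In particular, if $\alpha\in\cA_1$ then $N$ is H\"older continuous, uniformly in $\lambda$.
\end{thm}

The condition $\alpha\in\cA_1$ is exactly the right one.

\begin{thm}\label{iff}
Let $\lambda=1$ and let $\alpha$ be irrational. The following are equivalent.
\begin{enumerate}
\item $\alpha\in\cA_1$.
\item The $n$-step transfer matrices are bounded by $Cn^C$, uniformly in $E\in\Sigma$ and $x\in\R$.
\item $N$ is H\"older continuous.
\item $\alpha$ is Diophantine and $|G_k|\ge c|k|^{-C}$ for all $k\ne0$.
\end{enumerate}
\end{thm}

So the critical integrated density of states is not H\"older for almost every $\alpha$. By contrast, Qu and Wang \cite{QW} showed that another measure on the critical spectrum, a half-line spectral measure, is H\"older for almost every $\alpha$.

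\begin{rem}
We do not determine the optimal exponents. For fixed $\lambda\ne1$, the H\"older exponent $1/2$ of \cite{AJ2} remains the sharp one. Our method is specific to the cosine potential.
\end{rem}

\subsection{Growth of the cocycle and duality near the transition}

The main new ingredient is a product formula for the matrix elements of certain polynomials in the operator (Lemma \ref{identity}). It yields a bound on transfer matrices with the exact exponential rate and a prefactor $e^{CS_\nu}$ that does not depend on $\lambda$ (Theorem \ref{growth}). With this bound, the duality argument at a gap edge loses only powers of $|k|$ and $|\ln\lambda|^{-1}$ when $\alpha\in\cA_1$. This reaches $\lambda=e^{-1/|k|}$. The remaining distance to $\lambda=1$ is covered by the monotonicity theorem of \cite{BF}.

Several other ideas are borrowed. The formula is written in the chiral gauge; see \cite{WZ,JK}. At $\lambda=1$ our polynomials are those of the half-line operator in \cite{QW}, where other solutions are also expressed through them. Gaussian binomials entered the subject in \cite{CEY}. The treatment of sine products by cotangent sums follows \cite{L,AB}. In \S\ref{duality}, localization by interpolation comes from \cite{J}, the use of simplicity of dual eigenvalues from \cite{P}, and the comparison of degrees with Fourier supports from \cite{AJ2}.

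\section{Preliminaries}

We write $\zeta=e^{2\pi i\alpha}$, and $\|x\|_{\R/\Z}$ for the distance from $x$ to $\Z$. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Cocycles}

Let
\[
A(x)=\begin{pmatrix}E-2\lambda\cos2\pi x&-1\\1&0\end{pmatrix},\qquad A_n(x)=A(x+(n-1)\alpha)\cdots A(x).
\]
The Lyapunov exponent $L(E)\ge0$ satisfies the Thouless formula $L(E)=\int\ln|E-E'|\,dN(E')$ for $E\in\C$. On $\Sigma$ it equals $\max(0,\ln\lambda)$ \cite{BJ}. The fibered rotation number $\rho\in[0,1/2]$ satisfies $N=1-2\rho$. We use the following qualitative result.

\begin{thm}[{\cite[Theorems 1.1 and 4.1]{AJ2}}]\label{AJ}
Let $\alpha$ be Diophantine and $0<\lambda<1$. Every $G_k$ is non-empty. If $2\rho(E)\in\alpha\Z+\Z$, there is an analytic $Z:\R/\Z\to\mathrm{PSL}(2,\R)$ such that $Z(x+\alpha)A(x)Z(x)^{-1}$ is constant.
\end{thm}

\subsection{The rotation algebra and the dual model}

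The irrational rotation algebra is simple. Hence $U+U^*+\lambda(V+V^*)$ has spectrum $\Sigma$ for any two unitaries with $UV=\zeta VU$. We also use Aubry duality in the form
\begin{equation}\label{aubry}
\Sigma_\lambda=\lambda\Sigma_{1/\lambda},\qquad N_\lambda(E)=N_{1/\lambda}(E/\lambda).
\end{equation}

\subsection{Rational approximations}

Constants in this subsection are absolute. Let $p_\nu/q_\nu$ be the convergents of $\alpha$, with $q_0=1$. We have $q_{\nu+2}\ge2q_\nu$ and
\[
\sum_{j\le\nu}\ln a_j\le\ln q_\nu\le\sum_{j\le\nu}\ln(1+a_j)\le S_\nu .
\]
Put
\[
\Pi_r(x)=\prod_{i=0}^{r-1}|2\sin\pi(x+i\alpha)|,\qquad P_r=\Pi_r(\alpha)=\prod_{i=1}^r|1-\zeta^i|.
\]

\begin{lemma}[{\cite[Lemma 9.7]{AJ1}}]\label{97}
If a smallest factor is deleted from $\Pi_{q_\nu}(x)$, the remaining product lies between $q_\nu^{-C}$ and $q_\nu^C$.
\end{lemma}

\begin{lemma}\label{sudler}
For $\nu\geq1$:
\begin{enumerate}
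\item $\Pi_r(x)\le e^{CS_\nu}$ for $r\le q_\nu$ and $x\in\R$;
\item $P_r\ge e^{-CS_\nu}$ for $r<q_\nu$;
\item $\ln P_r\le-S_\nu/100+C\ln(2q_\nu)$ for some $r<q_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell_j=\sum_{0\le s<j}2^{-s/2}(1+\ln a_{j-s})$, so that $\sum_{j<\nu}\ell_j\le C\ln(2q_\nu)$. We first show that
\begin{equation}\label{block}
\Pi_{q_j}(x)\le2\pi\epsilon\,e^{C\ell_j/a_{j+1}}
\end{equation}
in two cases. In the first, $\epsilon=1$ and $x$ is arbitrary. In the second, $\epsilon\le1/2$, $a_{j+1}\ge2$, and $\|x+i_0\alpha\|_{\R/\Z}\le\epsilon/q_j$ for some $0\le i_0<q_j$.

Write $p/q=p_j/q_j$ and $\delta=\alpha-p/q$, so $q^2|\delta|<1/a_{j+1}$. If $x=t_0/q+u$ with $t_0\in\Z$, then $x+i\alpha\equiv t(i)/q+u+i\delta$, where $t(i)=t_0+ip\bmod q$. In the first case choose $t_0$ with $|u+(q-1)\delta/2|\le1/(2q)$. In the second choose it with $t(i_0)=0$ and $|u+i_0\delta|\le\epsilon/q$. In both cases $|u+i\delta|<1/q$ for $0\le i<q$, and the factor with $t(i)=0$ is at most $2\pi\epsilon/q$.

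The function $\ln(2\sin\pi x)$ is concave on $(0,1)$, so it lies below its tangent at $t/q$. Since $\prod_{t=1}^{q-1}2\sin(\pi t/q)=q$ and $\sum_{t=1}^{q-1}\cot(\pi t/q)=0$, the logarithm of the product of the other factors is at most
\[
\ln q+\pi q\delta\sum_{1\le t\le q/2}\big(\phi(t)-\phi(-t)\big)\cot\frac{\pi t}q .
\]
Here $\phi$ is $q$-periodic with $\phi(t(i))=i/q$. In other words, $\phi(t)$ is the fractional part of $\pm(t-t_0)q_{j-1}/q_j$. Summation by parts bounds the last term by $Cq^2|\delta|\sum_{t\le q/2}|\Phi(t)|/t^2$, where $\Phi(t)=\sum_{s=1}^t(\phi(s)-\phi(-s))$.

Let $r_s\ge2^{(s-1)/2}$ be the denominators of the convergents of $q_{j-1}/q_j=[a_j,\dots,a_1]$. Split $[1,t]$ greedily into blocks of lengths $r_s$, $s<j$. By the Denjoy--Koksma inequality each block contributes $O(1)$ to $\Phi(t)$. Hence
\[
|\Phi(t)|\le C\sum_{s:\,r_s\le t}\min(t/r_s,\,a_{j-s}),\qquad \sum_{t\le q/2}\frac{|\Phi(t)|}{t^2}\le C\sum_{s<j}\frac{1+\ln a_{j-s}}{r_s}\le C\ell_j .
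\]
This proves \eqref{block}.

Every $r<q_\nu$ can be written $\sum_{j<\nu}e_jq_j$ with $0\le e_j\le a_{j+1}$, so \eqref{block} gives (1). The case $r=q_\nu$ costs one more factor $2$. Part (2) follows from (1), because $P_r\,\Pi_{q_\nu-1-r}((r+1)\alpha)=P_{q_\nu-1}\ge q_\nu^{-C}$ by Lemma \ref{97}.

For (3), take $e_j=\lfloor a_{j+1}/100\rfloor$ and $r=\sum_{j<\nu}e_jq_j\le q_\nu/25$. Split $[1,r]$ into $e_j$ blocks of length $q_j$ for each $j$, longest first. The last point $i$ of a block of length $q_j$ satisfies
\[
\|i\alpha\|_{\R/\Z}\le\sum_{s\ge j}\frac{e_s}{q_{s+1}}\le\frac1{100}\sum_{s\ge j}\frac1{q_s}\le\frac1{25q_j}.
\]
So \eqref{block} applies with $2\pi\epsilon=2\pi/25<1/e$. We get $\ln P_r\le-\sum e_j+C\sum\ell_j$, and $\sum e_j\ge S_\nu/100-\nu$.
\end{proof}

Let $\gb nj_\varrho$ be the Gaussian binomial coefficient in base $\varrho$. The identities
\begin{equation}\label{qbin}
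\prod_{i=0}^{n-1}(1+\xi\varrho^i)=\sum_j\varrho^{j(j-1)/2}\gb nj_\varrho\xi^j,\qquad
\prod_{i=0}^{r}\frac1{1-\xi\varrho^i}=\sum_{j\ge0}\gb{r+j}j_\varrho\xi^j
\end{equation}
are classical. For $\varrho=\zeta^{\pm1}$, the first one and the maximum principle give
\begin{equation}\label{binbound}
\Big|\gb nj_\varrho\Big|\le\sup\Pi_n,\qquad \prod_{i=0}^{n-1}|1+\xi\varrho^i|\le\max(1,|\xi|)^n\sup\Pi_n .
\end{equation}

\section{Statements of the main estimates}

\subsection{Growth at every coupling and frequency}

\begin{thm}\label{growth}
There is an absolute constant $C$ such that, for every irrational $\alpha$, every $\lambda>0$, $E\in\Sigma$, $\nu\ge1$, $0\le n\le q_\nu$ and $x,y\in\R$,
\[
\|A_n(x+iy)\|\le e^{CS_\nu}\max\big(1,\lambda e^{2\pi|y|}\big)^n .
\]
\end{thm}

For $\alpha\in\cA_\kappa$ it is convenient to set
\[
\Omega(t)=\exp\big((\ln(t+3))^\kappa\big),\qquad t\ge0 .
\]
Then $\Omega(t)\ge t+3$ and $\Omega(Ct^C)\le\Omega(t)^{C'}$, so powers of $\Omega(t)$ absorb constants and powers of $t$. The least $\nu\ge1$ with $q_\nu>n$ is $O(\ln(n+3))$. Therefore
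\begin{equation}\label{poly}
\|A_n(x)\|\le\Omega(n)^C\max(1,\lambda)^n\quad(E\in\Sigma,\ x\in\R),\qquad \Omega(n)^{-C}\le P_n\le\Omega(n)^C,
\end{equation}
with $C$ independent of $\lambda$.

\subsection{Subcritical gaps with explicit dependence on the coupling}

\begin{thm}\label{sub}
Let $\alpha\in\cA_\kappa$ and $0<\lambda_0<1$. There is $C=C(\alpha,\kappa,\lambda_0)$ such that, for $\lambda=e^{-\tau}\in[\lambda_0,1)$ and $k\neq0$,
\[
\Omega(|k|+1/\tau)^{-C}\le\lambda^{-|k|}\,|G_k(\lambda)|\le\Omega(|k|+1/\tau)^{C}.
\]
\end{thm}

\subsection{Outline}

Theorems \ref{gaps} and \ref{holder} are deduced from these two estimates in \S\ref{conseq}. Theorem \ref{growth} is proved in \S\ref{secgrowth}, Theorem \ref{iff} in \S\ref{sharp}, and Theorem \ref{sub} in \S\ref{duality}.

\section{Spectral consequences of the main estimates}\label{conseq}

Let $\alpha\in\cA_\kappa$. By \eqref{aubry} it suffices to treat $\lambda\le1$.

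\subsection{Modulus of continuity: proof of Theorem \ref{holder}}\label{modulus}

Let $E\in\Sigma$, $E'\in\C$ and $\delta=|E'-E|<1$. Expand the $n$-step transfer matrix at $E'$ in powers of $E'-E$. By \eqref{poly}, its norm is at most $K(1+K\delta)^n$ with $K=\Omega(n)^C$. So $L(E')\le n^{-1}\ln K+K\delta$. For small $\delta$, take $n$ maximal with $K\le\delta^{-1/2}$. We obtain
\begin{equation}\label{Lmod}
L(E')\le C\exp\big(-c|\ln\delta|^{1/\kappa}\big).
\end{equation}
By the Thouless formula,
\[
L(E+i\delta)-L(E)=\frac12\int\ln\Big(1+\frac{\delta^2}{(E-t)^2}\Big)dN(t)\ge\frac{\ln2}2\big(N(E+\delta)-N(E-\delta)\big).
\]
Since $dN$ is supported on $\Sigma$, the theorem follows. \qed

\subsection{Reaching the critical coupling: proof of Theorem \ref{gaps}}

Let $h_k(\lambda)$ be the maximum of $L$ over the closure of $G_k(\lambda)$. We need the following case of the results of \cite{BF}. A proof is included in the appendix.

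\begin{thm}[Borgnia--Faust]\label{BF}
For $0<\lambda\le1$ the gap $G_k(\lambda)$ is non-empty, $h_k$ is continuously differentiable, and $0\le\lambda h_k'(\lambda)\le1$.
\end{thm}

The Combes--Thomas estimate gives $L(E)\ge c\operatorname{dist}(E,\Sigma)$ for $E\in[-4,4]$. Together with \eqref{Lmod}, it shows that
\begin{equation}\label{hG}
c|G_k|\le h_k,\qquad\text{and}\qquad h_k\le C\exp\big(-c\big|\ln|G_k|\big|^{1/\kappa}\big)\ \text{ if }|G_k|<1 .
\end{equation}

Let $\lambda=e^{-\tau}$ and $\lambda_0=\min(\Lambda^{-1},e^{-1})$. If $\tau\ge1/|k|$, then \eqref{main} follows from Theorem \ref{sub}. If $0\le\tau<1/|k|$, then Theorem \ref{BF}, \eqref{hG} and Theorem \ref{sub} give
\[
h_k(\lambda)\ge h_k(e^{-1/|k|})\ge c\,|G_k(e^{-1/|k|})|\ge\Omega(|k|)^{-C}.
\]
By \eqref{hG} again, $\ln|G_k(\lambda)|\ge-C(\ln(|k|+3))^{\kappa^2}$. Since $|G_k|\le8$ and $\tau|k|<1$, this proves \eqref{main}.

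For the last assertion we may assume that $|k|$ is large. Take $\tau=C_1(\ln(|k|+3))^\kappa/|k|$. Theorem \ref{sub} gives $|G_k(e^{-\tau})|\le\Omega(|k|)^{C-C_1}$. If $C_1$ is large, \eqref{hG} then gives $h_k(e^{-\tau})\le C/|k|$. Finally, $c|G_k(1)|\le h_k(1)\le h_k(e^{-\tau})+\tau$. \qed

\section{Growth of the cocycle: proof of Theorem \ref{growth}}\label{secgrowth}

Constants in this section are absolute. Put $\mu=\max(1,\lambda)$, $q=q_\nu$ and $K=e^{S_\nu}\ge\max(q,2)$.

\subsection{An exact formula}

For $z\ne0$ let
\[
b_j=b_j(z)=1+\lambda\zeta^jz,\qquad \tilde b_j=\tilde b_j(z)=1+\lambda\zeta^{-j}z^{-1}.
\]
For $|z|=1$ define $(Ju)_m=b_mu_{m+1}+\tilde b_{m-1}u_{m-1}$ on $l^2(\Z)$. Then $J=U+U^*+\lambda(V+V^*)$, where $(Uu)_m=u_{m+1}$ and $(Vu)_m=\zeta^mzu_{m+1}$. Since $UV=\zeta VU$, the self-adjoint operator $J$ has spectrum $\Sigma$.

Define monic polynomials by $Q_0=1$, $Q_1=E$ and
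\[
Q_{n+1}=EQ_n-\beta_nQ_{n-1},\qquad\beta_n=(1-\zeta^{-n})(1-\lambda^2\zeta^n).
\]

\begin{lemma}\label{identity}
For $r,j\ge0$ with $r+j=n$,
\begin{equation}\label{formula}
Q_n(J)_{m,\,m+r-j}=\gb nj_{1/\zeta}\ \prod_{i=1}^j\tilde b_{m-i}\ \prod_{i=0}^{r-1}b_{m+i}.
\end{equation}
All other entries of $Q_n(J)$ vanish.
\end{lemma}

\begin{proof}
Let $M_n$ be the matrix described by the right side. Then $M_0=1$ and $M_1=J$. We check that $JM_n-M_{n+1}=\beta_nM_{n-1}$ at the entry $(m,m+r-j)$, where now $r+j=n+1$. Both sides vanish if $r=0$ or $j=0$.

Let $r,j\ge1$, and put $X=\zeta^{-r}$, $Y=\zeta^{-j}$. All terms contain the factor
\[
\frac1{1-XY}\gb{n+1}j_{1/\zeta}\ \prod_{i=1}^{j-1}\tilde b_{m-i}\ \prod_{i=0}^{r-2}b_{m+i}.
\]
After removing it, the required identity reads
\begin{multline*}
(1-X)\tilde b_mb_{m+r-1}+(1-Y)\tilde b_{m-j}b_{m-1}-(1-XY)\tilde b_{m-j}b_{m+r-1}\\
=(1-X)(1-Y)(1-\lambda^2\zeta^n).
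\end{multline*}
Write $b_{m-1}=1+s$ and $\tilde b_m=1+t$. Then $b_{m+r-1}=1+s/X$ and $\tilde b_{m-j}=1+t/Y$. On the left side, the constant term is $(1-X)(1-Y)$, the coefficients of $s$ and of $t$ vanish, and the coefficient of $st$ is $-(1-X)(1-Y)/(XY)$. Since $st/(XY)=\lambda^2\zeta^n$, the identity holds.
\end{proof}

The matrix $Q_n(J)$ has at most $n+1$ non-zero diagonals. So \eqref{binbound} and Lemma \ref{sudler}(1) give
\begin{equation}\label{Qbound}
\sup_\Sigma|Q_n|=\|Q_n(J)\|\le K^C\mu^n,\qquad n\le q .
\end{equation}

\subsection{Lagrange interpolation}

Fix $E\in\Sigma$. Define $D_{-1}=0$, $D_0=1$ and
\begin{equation}\label{D}
D_r(z)=ED_{r-1}(\zeta z)-b_2(z)\tilde b_2(z)D_{r-2}(\zeta^2z).
\end{equation}
Thus $D_r$ is the determinant of a tridiagonal matrix on the sites $1,\dots,r$, with diagonal $E$, in which the two entries joining $j-1$ and $j$ have product $\gamma_j=b_j\tilde b_j$. It is a Laurent polynomial in $z$ with exponents in $[-r/2,r/2]$.

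\begin{lemma}\label{Dbound}
For $r<q$, the coefficient of $z^i$ in $D_r$ has modulus at most $K^C\mu^r\lambda^i$.
\end{lemma}

\begin{proof}
Let $z_j=-\lambda^{-1}\zeta^{-j}$ for $1\le j\le r+1$. At $z=z_j$ we have $\gamma_j=0$, $\gamma_{j-i}=\beta_i$ and $\gamma_{j+i}=\overline{\beta_i}$. The determinant therefore splits:
\[
D_r(z_j)=Q_{j-1}(E)\,\overline{Q_{r+1-j}(E)} .
\]
By \eqref{Qbound}, $|D_r(z_j)|\le K^C\mu^r$.

Interpolate the polynomial $z^{\lfloor r/2\rfloor}D_r(z)$, of degree at most $r$, at these $r+1$ nodes. On the circle $|z|=1/\lambda$, the Lagrange basis polynomials satisfy
\[
\prod_{i\ne j}\frac{|z-z_i|}{|z_j-z_i|}\le\frac{\sup\Pi_{j-1}\,\sup\Pi_{r+1-j}}{P_{j-1}P_{r+1-j}}\le K^C
\]
by Lemma \ref{sudler}. So $|D_r|\le K^C\mu^r$ on that circle, and Cauchy's estimate concludes the proof.
\end{proof}

\subsection{Return to the Schr\"odinger cocycle}

Let $U,V$ now be formal variables with $UV=\zeta VU$. The formal series $\sum c_{mn}V^nU^m$ supported in a translate of the cone $\{m\ge|n|\}$ form a ring. Let
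\[
\mathcal H=U^{-1}+U+\lambda(V+V^{-1})-E .
\]
The series $U\mathcal H-1$ is supported in $\{m\ge\max(1,|n|)\}$. By a geometric series, $\mathcal H$ has an inverse supported in $\{m\ge|n|+1\}$.

Put $T=VU$. Then $UT=\zeta TU$, and $V^nU^{m+1}$ is a unimodular multiple of $T^nU^{m-n+1}$. We can therefore group the terms of the inverse in two ways:
\[
\mathcal H^{-1}=\sum_{m\ge0}f_m(V)U^{m+1}=\sum_{r\ge0}g_r(T)U^{r+1}.
\]
Here $f_m$ is a Laurent polynomial with exponents in $[-m,m]$ and $g_r$ is a formal Laurent series. Writing $[z^n]$ for the coefficient of $z^n$, we have
\begin{equation}\label{fg}
\big|[z^n]f_m\big|=\big|[z^n]g_{m-n}\big| .
\end{equation}

Comparing powers of $U$ in $\mathcal H\mathcal H^{-1}=1$ gives $f_0=1$ and, with $f_{-1}=0$,
\[
f_m(z)=\big(E-\lambda(\zeta z+\zeta^{-1}z^{-1})\big)f_{m-1}(\zeta z)-f_{m-2}(\zeta^2z).
\]
So $f_m(e^{2\pi ix})$ is the determinant of $E-H$ restricted to $[1,m]$. We also have $\mathcal H=(1+\lambda T)U^{-1}-E+U(1+\lambda T^{-1})$. This gives $b_1g_0=1$ and, with $g_{-1}=0$,
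\[
b_1(z)g_r(z)=Eg_{r-1}(\zeta z)-\tilde b_2(z)g_{r-2}(\zeta^2z).
\]
By \eqref{D}, $g_r$ is the expansion at $z=0$ of $D_r/(b_1\cdots b_{r+1})$.

Let $0\le n\le m\le q/2$ and $r=m-n$. By \eqref{qbin},
\[
[z^n]g_r=\sum_{0\le i\le n+r/2}(-\lambda\zeta)^i\gb{r+i}i_\zeta\,[z^{n-i}]D_r .
\]
In this sum $r+i\le q$. So \eqref{binbound}, Lemma \ref{Dbound} and \eqref{fg} yield
\[
\big|[z^{\pm n}]f_m\big|\le K^C\mu^{m-n}\lambda^n,
\]
where we used that $f_m$ is real on the unit circle. Summing over $n$,
\[
|f_m(e^{2\pi i(x+iy)})|\le K^C\max(1,\lambda e^{2\pi|y|})^m .
\]
Up to signs and shifts of the phase, the entries of $A_m$ are $f_m$, $f_{m-1}$ and $f_{m-2}$. This proves the theorem for at most $q/2$ steps. A transfer matrix of at most $q$ steps is a product of two such matrices and at most one single step, and $\|A(x+iy)\|\le C\max(1,\lambda e^{2\pi|y|})$. \qed

\section{Sharpness of the arithmetic condition: proof of Theorem \ref{iff}}\label{sharp}

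By \eqref{poly} and Theorem \ref{gaps}, (1) implies (2) and (4). The argument of \S\ref{modulus} shows that (2) implies (3).

Assume (4), and let $N(E')-N(E)=\delta>0$. By the Diophantine condition, the interval $(N(E),N(E'))$ contains $k\alpha\bmod1$ for some $0<|k|\le C\delta^{-C}$. Then $E'-E\ge|G_k|\ge c\delta^C$, which is (3).

It remains to show that (3) implies (1). Let $N$ be $\gamma$-H\"older, with $0<\gamma\le1$. For $E\in\Sigma$ we have $L(E)=0$. So, for complex $E'$ with $|E'-E|\le\delta$,
\[
L(E')\le\int\ln\Big(1+\frac\delta{|E-t|}\Big)dN(t)\le C\int\Big(\frac\delta{|E-t|}\Big)^{\gamma/2}dN(t)\le C\delta^{\gamma/2}.
\]
Let $Q$ be a polynomial of degree $n$. The function $\ln|Q|-nL$ is subharmonic off $\Sigma$ and bounded at infinity. The maximum principle gives the Bernstein--Walsh inequality $|Q|\le e^{nL}\sup_\Sigma|Q|$ on $\C$. We draw two classical consequences. Cauchy's estimate on discs of radius $n^{-2/\gamma}$, and the limit at infinity, give respectively
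\begin{equation}\label{markov}
\sup_\Sigma|Q'|\le Cn^{2/\gamma}\sup_\Sigma|Q|,\qquad\text{and}\qquad\sup_\Sigma|Q|\ge1\ \text{ if $Q$ is monic}.
\end{equation}

Let $q=q_\nu\ge2$. By Lemma \ref{97}, $\sup\Pi_q$ and $\sup\Pi_{q-1}$ are at most $q^C$, and $P_{q-1}\ge q^{-C}$. For $\lambda=|z|=1$, the product of the $n$ factors $\tilde b$, $b$ in \eqref{formula} has modulus $\Pi_n(x)$ for some $x$. So Lemma \ref{identity} and \eqref{binbound} bound $Q_q$ and $Q_{q-1}$ by $q^C$ on $\Sigma$.

Since $\beta_1\cdots\beta_r=P_r^2$, the Christoffel--Darboux formula and \eqref{markov} give
\[
\sum_{r<q}\frac{Q_r^2}{P_r^2}=\frac{Q_q'Q_{q-1}-Q_qQ_{q-1}'}{P_{q-1}^2}\le q^C\qquad\text{on }\Sigma .
\]
Each $Q_r$ is real and monic, so $P_r\ge q^{-C}$ for all $r<q$. Lemma \ref{sudler}(3) and concavity of the logarithm now give
\[
S_\nu\le C\ln q_\nu\le C\nu\ln(1+S_\nu/\nu).
\]
Hence $S_\nu/\nu$ is bounded. \qed

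\section{Quantitative duality at gap edges: proof of Theorem \ref{sub}}\label{duality}

Here $\alpha\in\cA_\kappa$ and $\lambda=e^{-\tau}\in[\lambda_0,1)$. Constants may depend on $\alpha,\kappa,\lambda_0$, but not on $\lambda$ or $k$.

\subsection{The dual eigenfunctions}

By Theorem \ref{AJ}, $G_k=(E^-,E^+)$ with $E^-<E^+$, and at either endpoint $E$ the cocycle is conjugate to a constant. That constant is not hyperbolic, since $E\in\Sigma$. If it is elliptic, its rotation number lies in $\frac12(\alpha\Z+\Z)$, and a further conjugacy turns it into $\pm1$. So there are $\sigma\in\{\pm1\}$ and an analytic map $W:\R\to\R^2\setminus\{0\}$ with
\[
A(x)W(x)=\sigma W(x+\alpha),\qquad W(x+1)=\pm W(x).
\]
The argument of $W$ increases over $[0,1]$ by $\pi d$ for some integer $d$, which we call the degree of $W$. Computing the rotation number along $W$ gives $\rho=d\alpha/2+(1-\sigma)/4\bmod1$. Hence $|d|=|k|$, and $d$ and $\sigma$ are the same at both endpoints.

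We have $W(x)=(u(x),\sigma u(x-\alpha))$, where $u$ has frequencies in $\mathbb L=\Z+k/2$. Its Fourier coefficients form a decaying solution of $\hat H\psi=E\psi$, where
\[
(\hat H\psi)_n=\lambda(\psi_{n+1}+\psi_{n-1})+2\sigma\cos(2\pi n\alpha)\psi_n,\qquad n\in\mathbb L .
\]
The Wronskian is constant, so decaying solutions form a one-dimensional space. This space is invariant under complex conjugation and under $n\mapsto-n$. After rescaling $W$, we can therefore write
\[
u(x)=\gamma\sum_{n\in\mathbb L}\psi_ne^{2\pi inx},\qquad|\gamma|=1,
\]
where $\psi$ is real, is even or odd, and satisfies $\max|\psi_n|=|\psi_{n_0}|=1$ for some $n_0\ge0$. When the endpoint matters we write $\psi^\pm$ and $n_0^\pm$.

Apply \eqref{poly} with coupling $1/\lambda$. It shows that the $n$-step transfer matrices of $\hat H$ at energy $E$ are bounded by $\Omega(n)^C\lambda^{-n}$. It also shows that the determinant of $E-\hat H$ on any $n$ consecutive sites is bounded by $\Omega(n)^C$.

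Let $B$ be a large constant, to be fixed at the end of \S\ref{label}. Until then, the constants $C$ do not depend on $B$. Put
\[
m=\max(n_0^+,n_0^-,1/\tau,B),\qquad\Omega=\Omega(m),\qquad w=\lceil B\tau^{-1}\ln\Omega\rceil,\qquad\epsilon=\Omega^{-B/2}.
\]
Then $w\le Cm^3$ and $\lambda_0\Omega^{-B}\le\lambda^w\le\Omega^{-B}$.

\subsection{Localization}

\begin{lemma}\label{loc}
If $B$ is large, then
\begin{align}
|\psi_n|&\le\Omega(n)^C\lambda^{(n-n_0)/4}&&\text{for }n>n_0,\label{right}\\
|\psi_n|&\le\Omega^C\lambda^{n_0-n-3w}&&\text{for }0\le n\le n_0,\label{left}
\end{align}
and
\begin{equation}\label{tail}
\sum_{n\ge0,\ |n-n_0|\ge4w}|\psi_n|\le\epsilon .
\end{equation}
\end{lemma}

\begin{proof}
For an integer $\ell\ge0$ and $t\in\mathbb L$, let $\Delta(t)$ be the determinant of $E-\hat H$ on $[t-\ell,t+\ell]$. Cramer's rule and $|\psi|\le1$ give
\begin{equation}\label{cramer}
|\Delta(t)\psi_n|\le\Omega(\ell)^C\lambda^{\ell+1-|n-t|},\qquad|n-t|\le\ell .
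\end{equation}
By reflection symmetry, $\Delta(t)$ is a polynomial of degree $2\ell+1$ in $y_t=2\cos2\pi t\alpha$, with leading coefficient $\pm1$. Let $I\subset\mathbb L\cap[0,M]$ be a union of at most two intervals, with $2\ell+2$ points in all. Then
\[
\sum_{t\in I}\frac{\Delta(t)}{\prod_{t'\in I\setminus\{t\}}(y_t-y_{t'})}=\pm1 .
\]
We have $|y_t-y_{t'}|=|1-\zeta^{t-t'}||1-\zeta^{t+t'}|$. So the modulus of each denominator is a product of at most six ratios $P_i/P_j$ with $i,j\le2M$. By \eqref{poly}, there is $t\in I$ with
\begin{equation}\label{good}
|\Delta(t)|\ge\Omega(M)^{-C}.
\end{equation}

For \eqref{right}, take $j=\lfloor(n-n_0-1)/4\rfloor$, $\ell=3j$ and $I=[n_0,n_0+2j]\cup[n-2j,n+2j]$, so that $M\le 2n$. If $t$ lies in the second interval, \eqref{cramer} gives $|\psi_n|\le\Omega(n)^C\lambda^j$. If it lies in the first, \eqref{cramer} gives the same bound for $|\psi_{n_0}|$, and $|\psi_n|\le|\psi_{n_0}|$.

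For \eqref{left} we may assume $n_0-n>3w$. Take $\ell=n_0-n-w-1$ and $I=[n,n+2\ell+1]$, so that $M\le2n_0$. A point $t\in I$ with $t>n+2w$ satisfies $|t-n_0|\le\ell-w$. By \eqref{cramer} at $n_0$, it has $|\Delta(t)|\le\Omega^{C-B}$. For large $B$, the point in \eqref{good} must then lie in $[n,n+2w]$. Now \eqref{cramer} at $n$ gives \eqref{left}.

Finally, $\Omega(n_0+j)^C\lambda^{j/16}\le\Omega^{C'}$ for all $j\ge0$. This is clear for $j\le m^2$, and for $j>m^2$ it follows from $\tau j\ge\sqrt j$. So the sum in \eqref{tail} is at most $\Omega^C(\lambda^{3w/4}+\lambda^w)$, which is less than $\epsilon$ for large $B$.
\end{proof}

\subsection{The label determines the center of localization}\label{label}

\begin{lemma}\label{section}
Let $\Phi:\R\to\R^2$ be a trigonometric polynomial with frequencies in $\mathbb L$ of modulus at most $n_0+4w$. Assume that $\sup\|\Phi\|\ge1/2$ and $\|A(x)\Phi(x)-\sigma\Phi(x+\alpha)\|\le C\epsilon$ for all $x$. If $B$ is large, then $\inf\|\Phi\|\ge\Omega^{-C}$.
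\end{lemma}

\begin{proof}
The function $\|\Phi\|$ is $1$-periodic. By Bernstein's inequality, it is at least $1/4$ on an interval of length $cm^{-3}$. Since $\alpha$ is Diophantine, the orbit of any $x$ enters this interval at some time $j\le Cm^C$. By \eqref{poly},
\[
1/4\le\|\Phi(x+j\alpha)\|\le\Omega^C\big(\|\Phi(x)\|+\epsilon\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{center}
If $B$ is large, then $\big|n_0-|k|/2\big|\le4w+1$. If moreover $n_0\ge4w+1$, then $v=\sum_{n>0}\psi_n^2\sin2\pi n\alpha$ satisfies $|v|\ge\Omega^{-C}$.
\end{lemma}

\begin{proof}
Let $\tilde W$ be obtained from $W$ by keeping the frequencies with $||n|-n_0|\le4w$. By \eqref{tail}, $\|W-\tilde W\|\le C\epsilon$. Lemma \ref{section} gives $\|\tilde W\|\ge\Omega^{-C}$, so $\tilde W$ also has degree $d$. Its first coordinate thus has at least $|k|$ zeros in $[0,1)$. It has at most $2(n_0+4w)$ zeros there, so $|k|/2\le n_0+4w$. This proves the lemma when $n_0<4w+1$.

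Let $n_0\ge4w+1$, and put
\[
g(x)=\gamma\sum_{|n-n_0|\le4w}\psi_ne^{2\pi inx},\qquad\Gamma(x)=(g(x),\sigma g(x-\alpha)).
\]
Then $\tilde W=2\Re\Gamma$. The error $A(x)\Gamma(x)-\sigma\Gamma(x+\alpha)$ involves only the $\psi_n$ with $|n-n_0|\in\{4w,4w+1\}$, so it is $O(\epsilon)$. Hence Lemma \ref{section} applies to $\Re(\xi\Gamma)$ for every $|\xi|=1$. This means that the real matrix $M(x)$ with columns $\Re\Gamma$ and $\Im\Gamma$ has both singular values at least $\Omega^{-C}$.

In particular, $\det M=\sigma\Im\big(\overline{g(x)}g(x-\alpha)\big)$ has constant sign and modulus at least $\Omega^{-C}$. Its mean is $-\sigma v+O(\epsilon)$, which gives the bound on $v$.

The rows and the columns of a loop in $\mathrm{GL}(2,\R)$ have the same winding number, up to sign. The first column of $M$ is $\tilde W/2$ and its first row is $(\Re g,\Im g)$. So the argument of $g$ increases by $\pm\pi k$ over $[0,1]$. But $g$ is $e^{2\pi i(n_0-4w)x}$ times a polynomial in $e^{2\pi ix}$. By the argument principle, this increase is at least $2\pi(n_0-4w)$. Thus $|k|/2\ge n_0-4w$.
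\end{proof}

We now fix $B$, large enough for the above and so that $\epsilon\le1/16$. From here on, constants may depend on $B$. In particular $\lambda^{-w}\le\Omega^C$. Lemma \ref{center} gives $n_0^\pm\le|k|+C+C\sqrt m/\tau$, so $m\le C(|k|+1/\tau)^2$. It therefore suffices to prove
\begin{equation}\label{goal}
\Omega^{-C}\le\lambda^{-|k|}|G_k|\le\Omega^C .
\end{equation}

\subsection{Splitting of the two eigenvalues}

Let $\eta=|\psi_{1/2}|$ if $k$ is odd. If $k$ is even, let $\eta=|\psi_0|$ for even $\psi$ and $\eta=|\psi_1|$ for odd $\psi$. In all cases $|\psi_n|\le C\eta$ for $|n|\le1$. The bound on transfer matrices gives $1=|\psi_{n_0}|\le\Omega^C\lambda^{-n_0}\eta$, while \eqref{left} gives $\eta\le\Omega^C\lambda^{n_0}$. By Lemma \ref{center},
\begin{equation}\label{eta}
\Omega^{-C}\le\lambda^{-|k|/2}\eta^\pm\le\Omega^C .
\end{equation}
Note also that $\sum\psi_n^2\le\Omega^C$ by \eqref{tail}.

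\begin{lemma}\label{rough}
We have $|G_k|\le\Omega^C\lambda^{|k|/2}$.
\end{lemma}

\begin{proof}
We work with $\psi=\psi^-$. Since $|G_k|\le8$, Lemma \ref{center} and \eqref{eta} let us assume that $n_0\ge4w+1$, and that $\eta\le\Omega^{-C_1}$ with $C_1$ as large as we wish.

Let $\hat H_s$ be the operator $\hat H$ with potential $2\sigma\cos2\pi(n\alpha+s)$. Its spectrum is $\Sigma$, so $(\hat H_s-E^-)(\hat H_s-E^+)\ge0$. That is,
\[
|G_k|\,\langle f,(\hat H_s-E^-)f\rangle\le\|(\hat H_s-E^-)f\|^2\qquad\text{for all }f\in l^2(\mathbb L).
\]
Take $f=\psi\mathbf 1_{n>0}$ and $s=\pm\eta$. The vector $(\hat H-E^-)f$ is supported in $|n|\le1$ and is $O(\eta)$. So the right side is at most $\Omega^C\eta^2$, and
\[
\langle f,(\hat H_s-E^-)f\rangle=-4\pi\sigma sv+O(\Omega^C\eta^2).
\]
For the right sign of $s$ this is at least $\Omega^{-C}\eta$, by Lemma \ref{center}. Thus $|G_k|\le\Omega^C\eta$, and \eqref{eta} concludes the proof.
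\end{proof}

Let $C_2$ be a large constant. Suppose first that $|G_k|>\Omega^{-C_2}$. Then $\lambda^{|k|}\ge\Omega^{-C}$ by Lemma \ref{rough}, and \eqref{goal} holds. So assume from now on that $|G_k|\le\Omega^{-C_2}$.

The Wronskian $\omega_n=\lambda(\psi^+_{n+1}\psi^-_n-\psi^+_n\psi^-_{n+1})$ tends to $0$ and satisfies $\omega_n-\omega_{n-1}=|G_k|\psi_n^+\psi_n^-$. Hence
\begin{equation}\label{wr}
\omega_n=-|G_k|\sum_{j>n}\psi_j^+\psi_j^-,\qquad|\omega_n|\le\Omega^C|G_k| .
\end{equation}
Let $\langle\cdot,\cdot\rangle_+$ be the scalar product over $n\ge0$, in which the site $0$, if present, has weight $1/2$. We claim that
\begin{equation}\label{overlap}
1/4\le|\langle\psi^+,\psi^-\rangle_+|\le\Omega^C .
\end{equation}
Only the lower bound needs proof. Let $n_1=n_0^+$, $t=\psi^-_{n_1}/\psi^+_{n_1}\in[-1,1]$ and $\chi=\psi^--t\psi^+$. Then
\[
\chi_{n_1}=0,\qquad|\chi_{n_1+1}|=|\omega_{n_1}|/\lambda,\qquad(\hat H-E^+)\chi=-|G_k|\psi^- .
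\]
Transfer matrices over $O(w)$ steps are bounded by $\Omega^C$. So variation of constants gives $|\chi_n|\le\Omega^C|G_k|$ for $|n-n_1|\le12w+2$. By Lemma \ref{center}, all other $n\ge0$ lie in the tails \eqref{tail} of both $\psi^+$ and $\psi^-$. Thus $\|\chi\|_+\le\Omega^{C-C_2}+2\epsilon\le1/4$ for large $C_2$. As $\|\psi^-\|_+\ge1/\sqrt2$, we get
\[
t\langle\psi^+,\psi^-\rangle_+=\|\psi^-\|_+^2-\langle\chi,\psi^-\rangle_+\ge1/4,
\]
which proves \eqref{overlap}.

By \eqref{wr}, $-|G_k|\langle\psi^+,\psi^-\rangle_+$ equals $\omega_{-1/2}$ for odd $k$, and $(\omega_0+\omega_{-1})/2$ for even $k$. This quantity would vanish if $\psi^+$ and $\psi^-$ had the same parity. That is excluded by \eqref{overlap} and $|G_k|>0$. So the parities are opposite, and
\[
|G_k|\,|\langle\psi^+,\psi^-\rangle_+|=\begin{cases}2\lambda\eta^+\eta^-,&k\text{ odd},\\ \lambda\eta^+\eta^-,&k\text{ even}.\end{cases}
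\]
Together with \eqref{eta} and \eqref{overlap}, this gives \eqref{goal}. \qed

\appendix

\section{The monotonicity theorem of Borgnia and Faust}

We prove Theorem \ref{BF} for $\alpha\in\cA_\kappa$. The result and the argument belong to \cite{BF}.

Work in the rotation algebra with its trace $\tr$, and write $H=U+U^*+\lambda(V+V^*)$. For real $E\notin\Sigma$, let
\[
R=(H-E)^{-1},\qquad r_{m,n}=\tr\big(R\,e^{-\pi i\alpha mn}U^mV^n\big).
\]
The automorphism $(U,V)\mapsto(U^*,V^*)$ and the anti-automorphism $(U,V)\mapsto(U^*,V)$ fix $R=R^*$. So $r_{m,n}$ is real and even in each index, and $\sum r_{m,n}^2=\tr R^2$. From $R(H-E)=1$ we get, for $(m,n)\ne(0,0)$,
\begin{equation}\label{lattice}
e^{\pi i\alpha n}r_{m+1,n}+e^{-\pi i\alpha n}r_{m-1,n}+\lambda\big(e^{-\pi i\alpha m}r_{m,n+1}+e^{\pi i\alpha m}r_{m,n-1}\big)=Er_{m,n}.
\end{equation}

Let $\mathcal C=\{n\ge\max(1,|m|)\}$. Let $\chi$ equal $1/2$ on the diagonals $n=|m|$ and $1$ elsewhere. The real part of the left side of \eqref{lattice} defines a bounded real symmetric matrix. Let $\mathcal K$ be its restriction to $\mathcal C$. At a point $(n,n)$, the imaginary part of \eqref{lattice} says that $r_{n+1,n}+\lambda r_{n,n-1}=r_{n-1,n}+\lambda r_{n,n+1}$. So the neighbors of a diagonal point that lie in $\mathcal C$ contribute exactly half of the real part. Therefore
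\[
\mathcal Kr+\lambda r_{0,0}\,\delta_{(0,1)}=E\chi r\qquad\text{on }\mathcal C .
\]
Differentiate in $E$, pair with $r$, and use $\partial_Er_{0,0}=\tr R^2$. At an energy where $r_{0,0}=0$ we find
\begin{equation}\label{fraction}
2\lambda r_{0,1}=\frac{2\sum_{\mathcal C}\chi\,r_{m,n}^2}{\tr R^2}\in[0,1].
\end{equation}

In a gap, $L=\tr\ln|H-E|$. Hence $\partial_EL=-r_{0,0}$, $\partial_E^2L=-\tr R^2<0$ and $\partial_\lambda L=2r_{0,1}$. For $\lambda\le1$, \eqref{Lmod} shows that $L$ tends to $0$ at the endpoints of a gap. So whenever $G_k(\lambda)$ is non-empty, $h_k$ is attained at a unique non-degenerate critical point, which depends smoothly on $\lambda$. Then \eqref{fraction} gives $0\le\lambda h_k'\le1$.

By Theorem \ref{AJ}, this applies to all $\lambda<1$. Let $E_*$ be an accumulation point of the maximizers as $\lambda\uparrow1$. In the variables $(\lambda,E)$, the function $N$ is continuous and $L$ is upper semicontinuous. So at $\lambda=1$ we have $N(E_*)=k\alpha\bmod1$ and $L(E_*)\ge h_k(1/2)>0$. Hence $E_*\notin\Sigma$. The gap $G_k(1)$ is therefore non-empty, and the previous paragraph applies at $\lambda=1$ as well. \qed

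\end{document}
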